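\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\calK}{\mathcal{K}}

\begin{document}

\title[Hodge--Riemann relations from localization]{Hodge--Riemann relations from localization:
index-increasing Hamiltonian circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Karshon asked whether a closed symplectic manifold which carries a Hamiltonian circle action with
isolated fixed points satisfies the hard Lefschetz theorem. We give a positive answer, in every
dimension, when the moment map is index-increasing. In this case we prove the hard Lefschetz theorem
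and the Hodge--Riemann relations for the manifold and for all of its regular symplectic reductions,
and we deduce a Brunn--Minkowski inequality for the Duistermaat--Heckman function. The proof realizes
the Lefschetz forms as restrictions of diagonal forms on the fixed point set, and uses a recursion
modeled on that of B-splines. For an arbitrary moment map the question remains open; we bound the
kernel of each Lefschetz map by twice the number of fixed points which are out of order.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper derives the hard Lefschetz theorem and the Hodge--Riemann relations for a class of
symplectic manifolds, not assumed to be K\"ahler, from the signs in the localization formula. We
begin with the two properties in question.

Let $X$ be a closed oriented manifold or orbifold of dimension $2d$ with no real cohomology in odd
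degrees, and let $\eta\in H^2(X;\R)$. The pair $(X,\eta)$ satisfies the \textbf{hard Lefschetz
theorem} if, for $0\le 2k\le d$,
\begin{equation}\tag{HL}
\eta^{d-2k}:H^{2k}(X)\longrightarrow H^{2d-2k}(X)\quad\text{is an isomorphism.}
\end{equation}
It satisfies the \textbf{Hodge--Riemann relations} if, for the same $k$,
\begin{equation}\tag{HR}
(-1)^k\int_X x^2\eta^{d-2k}>0\quad\text{whenever } 0\ne x\in H^{2k}(X)\text{ and }x\,\eta^{d-2k+1}=0 .
\end{equation}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, with a Hamiltonian
circle action whose fixed points are isolated. The moment map $\mu:M\to\R$ is a perfect Morse
function, and its index at a fixed point $p$ is an even number $2\lambda(p)$. If the action preserves
a K\"ahler structure, then all the cohomology has type $(k,k)$, and $(M,[\omega])$ satisfies (HL) and
(HR) by Hodge theory. Karshon asked whether (HL) holds without the K\"ahler hypothesis. Tolman asked
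the weaker question of whether the even Betti numbers of $M$ are unimodal; see \cite{JHKLM} for both.

Unimodality was proved in dimension eight by Cho and Kim \cite{CK14}, and recently in dimension ten
by Cho \cite{Cho26}. In arbitrary dimension, Cho \cite{Cho16} proved it when the moment map is
\textbf{index-increasing}, that is, when
\begin{equation}\label{E:incr}
\lambda(p)<\lambda(q)\quad\Longrightarrow\quad\mu(p)<\mu(q)
\end{equation}
for all fixed points $p,q$. The hard Lefschetz theorem was proved by Cho and Kim \cite{CK16} when
$\mu$ is constant on the fixed points of each index, for instance when $\mu$ is self-indexing. That is
a closed condition on the critical values, whereas \eqref{E:incr} is an open one. Our main result
answers Karshon's question under the hypothesis \eqref{E:incr}, and it also covers the reduced spaces
$M_t:=\mu^{-1}(t)/S^1$ with their symplectic forms $\omega_t$ (see Theorems \ref{thm:mixed} and
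\ref{thm:red}).

\begin{theorem}\label{thm:intro-main}
Let $(M,\omega)$ be a closed connected Hamiltonian $S^1$-manifold with isolated fixed points and an
index-increasing moment map $\mu$. Then:
\begin{enumerate}
\item[(a)] $(M,[\omega])$ satisfies {\rm(HL)} and {\rm(HR)};
\item[(b)] $(M_t,[\omega_t])$ satisfies {\rm(HL)} and {\rm(HR)} for every regular value $t\in\mu(M)$.
\end{enumerate}
\end{theorem}

We prove part (a) in its mixed form, for all classes in an open convex cone which contains
$[\omega]$. Regarding part (b), note that for general Hamiltonian circle actions the property (HL)
does not descend to the reduced spaces, by examples of Lin \cite{Lin07}.

The proof starts from the localization formula. It expresses the integral of an equivariant class as
$\sum_p f(p)/e(p)$, where $f$ records the restrictions of the class to the fixed points, and where
$e(p)$, the product of the weights at $p$, has sign $(-1)^{\lambda(p)}$. A factor $c-\mu$ changes the
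signs of all the terms above the level $c$. The idea of inserting such factors in order to control the
signs is due to Cho and Kim \cite{CK14,Cho16}. We apply it to the whole quadratic form, rather than to
one class at a time. The Lefschetz form on $H^{2k}(M)$ is induced by a diagonal form on the fixed point
set, and the number of coefficients of the wrong sign turns out to be exactly the number accounted for
by classes of lower degree. This forces the primitive classes to have the right sign.

For a reduced space the same count is off by a factor of two. We therefore decompose its Lefschetz form
by the Cox--de Boor recursion for B-splines \cite{Cox,deBoor}, until we reach forms to which the count
applies. To climb back up the recursion we use the argument, familiar from McMullen's work on simple
polytopes \cite{McM}, by which Hodge--Riemann relations for the terms of a positive sum imply that the
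sum is nondegenerate.

One consequence concerns the Duistermaat--Heckman function $v(t)=\int_{M_t}\omega_t^{n-1}$. It is
log-concave in the K\"ahler case by Graham \cite{Graham}, but not for all Hamiltonian actions, by an
example of Karshon \cite{Karshon} with non-isolated fixed points. In Corollary \ref{cor:DH} we obtain
the following.

\begin{corol}
Under the hypotheses of Theorem \ref{thm:intro-main}, and for $n\ge2$, the function $v^{1/(n-1)}$ is
concave on $\mu(M)$. In particular, $v$ is log-concave.
\end{corol}

The hypothesis \eqref{E:incr} is automatic if $b_{2k}(M)=1$ for all $2k<n$, so for such manifolds all
of the above holds unconditionally; see Corollary \ref{cor:ci}.

We do not settle Karshon's question for arbitrary moment maps. In that generality the method gives the
following bound (see Theorem \ref{thm:defect}).

\begin{theorem}\label{thm:intro-defect}
Let $(M,\omega)$ be any closed connected Hamiltonian $S^1$-manifold of dimension $2n$ with isolated
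fixed points. Suppose that \eqref{E:incr} holds once $r$ of the fixed points are discarded. Then
\[
\dim\ker\bigl([\omega]^{n-2k}:H^{2k}(M)\to H^{2n-2k}(M)\bigr)\le 2r\qquad(0\le 2k\le n).
\]
In particular, $b_{2k}(M)\le b_{2k+2}(M)+2r$ for $2k<n$.
\end{theorem}

\section{Preliminaries}
Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n>0$, with a
Hamiltonian action of $S^1$, moment map $\mu$, and finite fixed point set $Z$. After dividing the
circle by a finite subgroup, we may assume that the action is effective. Cohomology has real
coefficients. For $p\in Z$ let $2\lambda(p)$ be the Morse index of $\mu$, and let $e(p)$ be the product
of the weights of $T_pM$. We choose the signs so that the weights at the minimum are positive. Then
\[
\operatorname{sign}e(p)=(-1)^{\lambda(p)} .
\]
We write $H^*_{S^1}(pt)=\R[u]$, normalized so that the equivariant Euler class of $T_pM$ is $e(p)u^n$
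and the equivariant symplectic class restricts to $-\mu(p)u$ at $p$. Set
\[
h_k:=\#\{p\in Z:\lambda(p)=k\},\qquad m_k:=h_k+h_{k-2}+h_{k-4}+\cdots ,
\]
with $h_k=m_k=0$ for $k<0$.

\subsection{The degree filtration}
For $\alpha\in H^{2k}_{S^1}(M)$, the assignment $p\mapsto\alpha|_p/u^k$ is a real function on $Z$. Let
$W_k\subset\R^Z$ be the space of these functions, and let $W_{-1}=0$. Then $W_kW_l\subset W_{k+l}$, and
multiplication by $u$ shows that $W_{k-1}\subset W_k$. The space $W_0$ consists of the constants, and
$\mu\in W_1$.

The next proposition collects standard facts. Parts (a) and (b) are due to Kirwan \cite{Kirwan} (see
also \cite{GT}), and part (c) is the localization formula of Atiyah--Bott and Berline--Vergne
\cite{AB,BV}.

\begin{prop}\label{prop:basic}
\begin{enumerate}
\item[(a)] The map $H^{2k}_{S^1}(M)\to W_k$ is bijective, and forgetting the action induces a ring
isomorphism $\bigoplus_kW_k/W_{k-1}\cong H^*(M)$, under which $-\mu\in W_1$ goes to $[\omega]$. One has
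$\dim H^{2k}(M)=h_k=h_{n-k}$.
\item[(b)] For each $p\in Z$ there is $f_p\in W_{\lambda(p)}$ such that $f_p(p)\ne0$, and $f_p(q)=0$ for
all $q\ne p$ with $\mu(q)\le\mu(p)$. There is also $f'_p\in W_{n-\lambda(p)}$ such that $f'_p(p)\ne0$,
and $f'_p(q)=0$ for all $q\ne p$ with $\mu(q)\ge\mu(p)$.
\item[(c)] For $f\in W_n$, the sum $\sum_{p\in Z}f(p)/e(p)$ is the integral over $M$ of the image of $f$
in $H^{2n}(M)$. In particular, it vanishes for $f\in W_{n-1}$.
\end{enumerate}
\end{prop}

By (a), $\dim W_k=h_0+\dots+h_k=m_k+m_{k-1}$. Moreover $h_k\ge1$ for $0\le k\le n$, because
$[\omega]^k\ne0$.

\begin{lemma}\label{lem:restrict}
Restriction of functions maps $W_k$ isomorphically onto the space of all functions on
$\{p\in Z:\lambda(p)\le k\}$, and also onto the space of all functions on
$\{p\in Z:\lambda(p)\ge n-k\}$.
\end{lemma}

\begin{proof}
Order the points with $\lambda\le k$ by the values of $\mu$. The matrix $(f_p(q))$ is then triangular
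with nonzero diagonal, so the first restriction map is surjective. Its source and target have the same
dimension. For the second map use the functions $f'_p$.
\end{proof}

\subsection{Reduced spaces}
Let $t\in\mu(M)$ be a regular value. Then $M_t$ is a closed symplectic orbifold of dimension $2n-2$, and
it satisfies Poincar\'e duality over $\R$. Restriction to $\mu^{-1}(t)$ gives the Kirwan homomorphism
$H^*_{S^1}(M)\to H^*(M_t)$. We regard its component of degree $2k$ as a map
$\kappa_k:W_k\to H^{2k}(M_t)$. We need Kirwan's surjectivity theorem \cite{Kirwan} and Kalkman's
formula \cite{Kalkman}, in the following form.

\begin{prop}\label{prop:kirwan}
The Kirwan homomorphism is surjective, $\kappa_1(t-\mu)=[\omega_t]$, and for $f\in W_{n-1}$,
\begin{equation}\label{E:kalkman}
\int_{M_t}\kappa_{n-1}(f)=\sum_{\mu(p)<t}\frac{f(p)}{e(p)}=-\sum_{\mu(p)>t}\frac{f(p)}{e(p)} .
\end{equation}
\end{prop}

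The second equality in \eqref{E:kalkman} is Proposition \ref{prop:basic}(c).

\subsection{Symmetric forms}
For a symmetric bilinear form $Q$ on a finite-dimensional real vector space, we denote its positive
index, negative index and nullity by $n_+(Q)$, $n_-(Q)$ and $n_0(Q)$.

\begin{lemma}\label{lem:linalg}
Let $Q$ and $Q'$ be symmetric forms on $E$ and $E'$.
\begin{enumerate}
\item[(a)] The largest dimension of a negative semidefinite subspace of $E$ is $n_-(Q)+n_0(Q)$.
\item[(b)] Let $L:E'\to E$ be a linear map with $Q(Lx,Ly)=Q'(x,y)$. Then $n_-(Q)\ge n_-(Q')$. If both
forms are nondegenerate and $n_-(Q)=n_-(Q')$, then $Q$ is positive definite on $(LE')^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
A negative semidefinite subspace meets a positive definite one trivially, and the resulting bound is
attained by a coordinate subspace in a diagonalizing basis. This proves (a). In (b), the map $L$ sends a
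negative definite subspace injectively onto a negative definite subspace. If $Q'$ is nondegenerate, then
$L$ is injective, $E=LE'\oplus(LE')^\perp$, and the indices of the two summands add up to those of $Q$.
\end{proof}

\section{The Lefschetz forms of \texorpdfstring{$M$}{M}}\label{sec:M}
In this section we prove Theorem \ref{thm:intro-main}(a) and Theorem \ref{thm:intro-defect}. Both follow
from a single inequality, applied in two consecutive degrees.

\subsection{A bound on the negative index}
By Proposition \ref{prop:basic}(a), a class $\eta\in H^2(M)$ lifts to a function $\ell\in W_1$, which is
unique up to an additive constant.

\begin{defin}
Let $Z'\subset Z$. A class $\eta\in H^2(M)$ is \textbf{index-increasing on $Z'$} if its lifts $\ell$
satisfy $\ell(p)>\ell(q)$ for all $p,q\in Z'$ with $\lambda(p)<\lambda(q)$. The classes which are
index-increasing on $Z$ form an open convex cone $\calK\subset H^2(M)$, possibly empty.
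\end{defin}

Since $-\mu$ is a lift of $[\omega]$, the moment map satisfies \eqref{E:incr} if and only if
$[\omega]\in\calK$.

\begin{prop}\label{prop:bound}
Let $Z'\subset Z$ and $r=\#(Z\setminus Z')$. Let $0\le 2k\le n$, and let $\eta_1,\dots,\eta_{n-2k}$ be
index-increasing on $Z'$. Then the form
\begin{equation}\label{E:Bk}
B_k(x,y):=(-1)^k\int_Mx\,y\,\eta_1\cdots\eta_{n-2k}
\end{equation}
on $H^{2k}(M)$ satisfies
\[
n_-(B_k)+n_0(B_k)\le m_{k-1}-m_{k-2}+r .
\]
Equivalently, $n_+(B_k)\ge m_k-m_{k-1}-r$.
\end{prop}

\begin{proof}
For $k\le i\le n-k-1$, choose a lift $\ell_i$ of $\eta_{i-k+1}$ which is positive at the points of $Z'$
with $\lambda\le i$ and negative at those with $\lambda>i$. There is a nonempty open interval of additive
constants with this property, so we may also arrange that $\ell_i$ vanishes nowhere on $Z$. Consider the
nondegenerate diagonal form
\[
B(f,g):=(-1)^k\sum_{p\in Z}\frac{\ell_k(p)\cdots\ell_{n-k-1}(p)}{e(p)}\,f(p)g(p)
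\]
on $\R^Z$. At a point $p\in Z'$ with $\lambda(p)=l$, the negative factors $\ell_i(p)$ are those with
$i<l$. Hence the coefficient of $B$ at $p$ has sign
\[
\begin{cases}
(-1)^{k-l}&\text{if }l\le k,\\
+1&\text{if }k\le l\le n-k,\\
(-1)^{l-(n-k)}&\text{if }l\ge n-k .
\end{cases}
\]
Since $h_l=h_{n-l}$, it follows that $n_-(B)\le 2m_{k-1}+r$.

By Proposition \ref{prop:basic}(c), the restriction of $B$ to $W_k$ is the pullback of $B_k$ along the
projection $W_k\to H^{2k}(M)$, whose kernel is $W_{k-1}$. Take a negative semidefinite subspace of
$H^{2k}(M)$ of dimension $n_-(B_k)+n_0(B_k)$. Its preimage in $W_k$ is negative semidefinite for $B$, so
Lemma \ref{lem:linalg}(a) gives
\[
n_-(B_k)+n_0(B_k)+(m_{k-1}+m_{k-2})\le n_-(B)\le 2m_{k-1}+r .
\]
This is the first inequality. It is equivalent to the second because
$\dim H^{2k}(M)=h_k=m_k-m_{k-2}$.
\end{proof}

\subsection{The hard Lefschetz theorem and its defect}

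\begin{theorem}\label{thm:defect}
Let $Z'\subset Z$ and $r=\#(Z\setminus Z')$. Let $0\le2k\le n$, and let
$\eta_0,\eta_1,\dots,\eta_{n-2k}$ be index-increasing on $Z'$. Then the kernel of
\[
\eta_1\cdots\eta_{n-2k}:H^{2k}(M)\longrightarrow H^{2n-2k}(M)
\]
has dimension at most $2r$.
\end{theorem}

\begin{proof}
By Poincar\'e duality this kernel has dimension $n_0(B_k)$. For $k=0$, Proposition \ref{prop:bound} gives
$n_0(B_0)\le r$. For $k\ge1$, let $B_{k-1}$ be the form \eqref{E:Bk} on $H^{2k-2}(M)$ associated with the
classes $\eta_0,\eta_0,\eta_1,\dots,\eta_{n-2k}$. Then
\begin{equation}\label{E:shift}
B_k(\eta_0x,\eta_0y)=-B_{k-1}(x,y).
\end{equation}
By Lemma \ref{lem:linalg}(b), and by Proposition \ref{prop:bound} in degrees $k-1$ and $k$,
\begin{equation}\label{E:squeeze}
m_{k-1}-m_{k-2}-r\le n_+(B_{k-1})\le n_-(B_k)\le m_{k-1}-m_{k-2}+r-n_0(B_k).
\end{equation}
Therefore $n_0(B_k)\le2r$.
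\end{proof}

Taking all $\eta_i$ equal to $[\omega]$ gives the first assertion of Theorem \ref{thm:intro-defect}. The
second follows because, for $2k<n$, the kernel of $[\omega]$ on $H^{2k}(M)$ is contained in that of
$[\omega]^{n-2k}$. When $r=0$ we obtain the mixed form of Theorem \ref{thm:intro-main}(a).

\begin{theorem}\label{thm:mixed}
Let $0\le2k\le n$ and $\eta_0,\eta_1,\dots,\eta_{n-2k}\in\calK$. Then multiplication by
$\eta_1\cdots\eta_{n-2k}$ is an isomorphism $H^{2k}(M)\to H^{2n-2k}(M)$, and
\[
(-1)^k\int_Mx^2\,\eta_1\cdots\eta_{n-2k}>0
\]
for every nonzero $x\in H^{2k}(M)$ such that $x\,\eta_0\eta_1\cdots\eta_{n-2k}=0$.
\end{theorem}

\begin{proof}
For $k=0$, Proposition \ref{prop:bound} with $r=0$ says that $B_0$ is positive definite. Let $k\ge1$. By
Theorem \ref{thm:defect} with $r=0$, the forms $B_k$ and $B_{k-1}$ are nondegenerate, and by
\eqref{E:squeeze} we have $n_-(B_k)=n_-(-B_{k-1})$. Thus \eqref{E:shift} and Lemma \ref{lem:linalg}(b)
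show that $B_k$ is positive definite on the orthogonal complement of $\eta_0H^{2k-2}(M)$. By Poincar\'e
duality, this complement is the kernel of $\eta_0\eta_1\cdots\eta_{n-2k}$.
\end{proof}

\section{Truncated forms}\label{sec:trunc}
In this section we introduce a family of forms on $W_k$ which contains the Lefschetz forms of the reduced
spaces, and we calculate their signatures. We assume that $\mu$ is index-increasing, and we fix real
numbers $c_0,\dots,c_{n-1}$ such that for all $p\in Z$,
\begin{equation}\label{E:sep}
\mu(p)<c_i\ \text{ if }\lambda(p)\le i,\qquad \mu(p)>c_i\ \text{ if }\lambda(p)>i .
\end{equation}
Since every $h_k$ is positive, $c_0<c_1<\dots<c_{n-1}$.

\subsection{Definition and a recursion}

\begin{defin}\label{def:trunc}
Let $k\ge0$ and $-1\le i<j\le n$ be integers such that $d:=n-2k-(j-i)\ge0$. Set
$R_{i,j}:=\prod_{i<l<j}(c_l-\mu)$. For $t\in\R$, the \textbf{truncated form} $Q^k_{i,j,t}$ on $W_k$ is
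\[
Q^k_{i,j,t}(f,g):=\sum_{\mu(p)<t}\frac{R_{i,j}(p)\,(t-\mu(p))^d}{e(p)}\,f(p)g(p).
\]
\end{defin}

Here $t$ may be a critical value. If $d\ge1$, then the form depends continuously on $t$. The function
$R_{i,j}(t-\mu)^dfg$ belongs to $W_{n-1}$, so Proposition \ref{prop:basic}(c) gives a second expression
(in which $0^0=1$):
\begin{equation}\label{E:upper}
Q^k_{i,j,t}(f,g)=-\sum_{\mu(p)\ge t}\frac{R_{i,j}(p)\,(t-\mu(p))^d}{e(p)}\,f(p)g(p).
\end{equation}

\begin{lemma}\label{lem:rec}
With the notation of Definition \ref{def:trunc}, the following hold.
\begin{enumerate}
\item[(a)] If $k\ge1$ and $f,g\in W_{k-1}$, then
\[
Q^k_{i,j,t}\bigl((t-\mu)f,(t-\mu)g\bigr)=Q^{k-1}_{i,j,t}(f,g).
\]
\item[(b)] Let $0\le i<j\le n-1$ and $d\ge1$, and write $t=\theta c_i+(1-\theta)c_j$. Then
\[
Q^k_{i,j,t}=\theta\,Q^k_{i-1,j,t}+(1-\theta)\,Q^k_{i,j+1,t}.
\]
\item[(c)] Under the hypotheses of {\rm(b)}, for $f\in W_k$ and $g\in W_{k-1}$,
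\begin{align*}
Q^k_{i-1,j,t}\bigl(f,(t-\mu)g\bigr)&=Q^k_{i,j,t}\bigl(f,(c_i-\mu)g\bigr),\\
Q^k_{i,j+1,t}\bigl(f,(t-\mu)g\bigr)&=Q^k_{i,j,t}\bigl(f,(c_j-\mu)g\bigr).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Lowering $k$ by one raises $d$ by two, which gives (a). Passing from $(i,j)$ to $(i-1,j)$, respectively
to $(i,j+1)$, replaces one factor $t-\mu$ by $c_i-\mu$, respectively by $c_j-\mu$. This gives (c), and
also (b), because $t-\mu=\theta(c_i-\mu)+(1-\theta)(c_j-\mu)$.
\end{proof}

Part (b) is the recursion of de Boor's algorithm \cite{deBoor}, with the numbers $c_i$ as knots.

\subsection{Signatures}

\begin{defin}
A symmetric form $Q$ on $W_k$ is \textbf{standard} if $(-1)^kQ$ is nondegenerate, with positive index
$m_k$ and negative index $m_{k-1}$.
\end{defin}

\begin{prop}\label{prop:standard}
Let $0\le k\le i<j\le n-k-1$ and $c_i\le t\le c_j$. Then $Q^k_{i,j,t}$ is standard.
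\end{prop}

The proof is by induction on $k$. The recursion leaves the range of Proposition \ref{prop:standard} when
$i$ reaches $k-1$ or $j$ reaches $n-k$, and we treat these two cases first.

\begin{lemma}\label{lem:boundary}
Let $k\ge0$. If $k\ge1$, assume that Proposition \ref{prop:standard} holds with $k-1$ in place of $k$.
Then the following forms are standard:
\begin{enumerate}
\item[(a)] $Q^k_{k-1,j,t}$, for $k<j\le n-k-1$ and $c_k\le t\le c_j$;
\item[(b)] $Q^k_{i,n-k,t}$, for $k\le i<n-k-1$ and $c_i\le t\le c_{n-k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be one of these forms. We first find a subset $S\subset Z$ and a nondegenerate diagonal form $B$
on $\R^S$ with three properties: the restriction map $W_k\to\R^S$ is injective, the pullback of $B$ to
$W_k$ is $(-1)^kQ$, and $n_-(B)=m_{k-1}$.

In case (a), take $S=\{p:\mu(p)<t\}$, and let $B$ be $(-1)^k$ times the sum in Definition
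\ref{def:trunc}. Since $t\ge c_k$, the set $S$ contains all points with $\lambda\le k$, so the restriction
map is injective by Lemma \ref{lem:restrict}. Let $p\in S$ and $l=\lambda(p)$. Since $t\le c_j$, we have
$l\le j$, and hence exactly $\max(l,k)-k$ factors of $R_{k-1,j}(p)$ are negative. The coefficient of $B$
at $p$ therefore has sign
\[
(-1)^k(-1)^{\max(l,k)-k}(-1)^l=(-1)^{\max(l,k)-l}.
\]
It is negative exactly when $l=k-1,k-3,\dots$, so $n_-(B)=m_{k-1}$.

In case (b) the exponent is $d=i-k$. Take $S=\{p:\mu(p)>t\}$ if $d>0$, and $S=\{p:\mu(p)\ge t\}$ if
$d=0$. Let $B$ be $(-1)^k$ times the right hand side of \eqref{E:upper}. Since $t\le c_{n-k-1}$, the set
$S$ contains all points with $\lambda\ge n-k$, so the restriction map is again injective. Let $p\in S$
and $l=\lambda(p)$. Since $t\ge c_i$, we have $l>i$, and hence exactly $\min(l,n-k)-i-1$ factors of
$R_{i,n-k}(p)$ are negative. The coefficient of $B$ at $p$ therefore has sign
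\[
(-1)^{k+1}(-1)^{\min(l,n-k)-i-1}(-1)^{i-k}(-1)^l=(-1)^{l-\min(l,n-k)}.
\]
It is negative exactly when $l=n-k+1,n-k+3,\dots$, so once more $n_-(B)=m_{k-1}$.

Next we find a subspace $U\subset W_k$ of dimension $m_{k-1}$ on which $B$ is negative definite. If
$k=0$, take $U=0$. If $k\ge1$, then by Lemma \ref{lem:rec}(a) the pullback of $Q$ along multiplication by
$t-\mu$ is $Q^{k-1}_{k-1,j,t}$ in case (a), and $Q^{k-1}_{i,n-k,t}$ in case (b). Both forms lie in the
range of Proposition \ref{prop:standard} for $k-1$, so they are standard. Consequently $W_{k-1}$ has a
subspace of dimension $m_{k-1}$ on which $(-1)^{k-1}$ times the pullback is positive definite. Its product
with $t-\mu$ is the required subspace $U$.

Regard $W_k$ as a subspace of $\R^S$. Since $B$ is nondegenerate and $\dim U=n_-(B)$, the orthogonal
complement $U^\perp\subset\R^S$ is positive definite. The orthogonal decomposition
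$W_k=U\oplus(U^\perp\cap W_k)$ shows that $(-1)^kQ$ is nondegenerate, with negative index $m_{k-1}$ and
positive index $\dim W_k-m_{k-1}=m_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:standard}]
We use induction on $k$ and, for fixed $k$, descending induction on $j-i$. The hypotheses imply that
$d\ge1$. For $t\in[c_i,c_j]$ write
\[
Q_t=Q^k_{i,j,t},\qquad Q'_t=Q^k_{i-1,j,t},\qquad Q''_t=Q^k_{i,j+1,t}.
\]
The form $Q'_t$ is standard, by the descending induction if $i>k$, and by Lemma \ref{lem:boundary}(a) if
$i=k$. Likewise $Q''_t$ is standard, by the descending induction if $j<n-k-1$, and by Lemma
\ref{lem:boundary}(b) if $j=n-k-1$.

We claim that each of $(-1)^kQ'_t$ and $(-1)^kQ''_t$ is positive definite on its own orthogonal complement
of $(t-\mu)W_{k-1}$. For $k=0$ both forms are positive definite. For $k\ge1$, their pullbacks along
multiplication by $t-\mu$ are $(-1)^kQ^{k-1}_{i-1,j,t}$ and $(-1)^kQ^{k-1}_{i,j+1,t}$, by Lemma
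\ref{lem:rec}(a). By the induction on $k$ these are nondegenerate with negative index $m_{k-1}$, so the
claim follows from Lemma \ref{lem:linalg}(b).

Suppose that $f\ne0$ lies in the radical of $Q_t$. By Lemma \ref{lem:rec}(c), $f$ is orthogonal to
$(t-\mu)W_{k-1}$ with respect to both $Q'_t$ and $Q''_t$. By Lemma \ref{lem:rec}(b) and the claim, for
some $\theta\in[0,1]$ we have
\[
0=(-1)^kQ_t(f,f)=\theta\,(-1)^kQ'_t(f,f)+(1-\theta)\,(-1)^kQ''_t(f,f)>0,
\]
a contradiction. Thus $Q_t$ is nondegenerate for every $t\in[c_i,c_j]$. It is continuous in $t$ because
$d\ge1$, so its signature is constant on this interval. At $t=c_i$ we have $Q_t=Q'_t$, which is standard.
\end{proof}

\section{Hodge--Riemann relations for the reduced spaces}\label{sec:red}
We now prove Theorem \ref{thm:intro-main}(b) and derive the corollaries stated in the introduction.

\subsection{The main theorem}

\begin{theorem}\label{thm:red}
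Assume that $\mu$ is index-increasing, and let $t\in\mu(M)$ be a regular value. Then $(M_t,[\omega_t])$
satisfies {\rm(HL)} and {\rm(HR)}.
\end{theorem}

\begin{proof}
Fix $c_0<\dots<c_{n-1}$ as in \eqref{E:sep}. For $0\le2l\le n-1$ define
\[
g_l:=\begin{cases}
\#\{p\in Z:\lambda(p)=l,\ \mu(p)<t\}&\text{if }t\le c_{n-1-l},\\
\#\{p\in Z:\lambda(p)=n-l,\ \mu(p)>t\}&\text{if }t\ge c_l .
\end{cases}
\]
At least one of the two cases applies, and if both do, then both give $h_l$. For $0\le2k\le n-1$, let
$A_k(x,y)=\int_{M_t}xy\,[\omega_t]^{n-1-2k}$ be the Lefschetz form on $H^{2k}(M_t)$. We will show that
$A_k$ is nondegenerate, with
\begin{equation}\label{E:inertia}
n_+(A_k)=\sum_{l\le k,\ l\text{ even}}g_l,\qquad n_-(A_k)=\sum_{l\le k,\ l\text{ odd}}g_l .
\end{equation}
By Proposition \ref{prop:kirwan}, the pullback of $A_k$ along the surjection $\kappa_k$ is the form
\begin{equation}\label{E:Qt}
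Q^k_t(f,g)=\sum_{\mu(p)<t}\frac{(t-\mu(p))^{n-1-2k}}{e(p)}\,f(p)g(p)
\end{equation}
on $W_k$. The two forms have the same positive and negative indices, and $A_k$ is nondegenerate if and
only if $\kappa_k$ vanishes on the radical of $Q^k_t$. There are three cases.

\emph{Case 1: $c_k<t<c_{n-1-k}$.} Then $t\in[c_i,c_{i+1}]$ for some $i$ with $k\le i\le n-k-2$, and
$Q^k_t=Q^k_{i,i+1,t}$. This form is standard by Proposition \ref{prop:standard}. Since $g_l=h_l$ for all
$l\le k$, we obtain \eqref{E:inertia}.

\emph{Case 2: $t\le c_k$.} All points of $S=\{p:\mu(p)<t\}$ have $\lambda\le k$, so the restriction map
$W_k\to\R^S$ is surjective by Lemma \ref{lem:restrict}. By \eqref{E:Qt}, $Q^k_t$ is the pullback of a
nondegenerate diagonal form on $\R^S$ with signs $(-1)^{\lambda(p)}$. This gives \eqref{E:inertia}, and it
shows that the radical consists of those $f\in W_k$ which vanish on $S$. For such $f$, the class
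$\kappa_k(f)$ pairs to zero with all of $H^*(M_t)$ by Proposition \ref{prop:kirwan}. Hence
$\kappa_k(f)=0$.

\emph{Case 3: $t\ge c_{n-1-k}$.} All points of $S=\{p:\mu(p)>t\}$ have $\lambda\ge n-k$, so $W_k\to\R^S$
is surjective. By the last expression in \eqref{E:kalkman}, $Q^k_t$ is the pullback of a nondegenerate
diagonal form on $\R^S$ with signs $(-1)^{n-\lambda(p)}$. We conclude as in Case 2.

The nondegeneracy of the forms $A_k$ is (HL). By \eqref{E:inertia}, $A_0$ is positive definite, and for
$k\ge1$ the forms $(-1)^kA_k$ and $(-1)^kA_{k-1}$ have the same negative index. The second is the pullback
of the first along multiplication by $[\omega_t]$. By Lemma \ref{lem:linalg}(b), $(-1)^kA_k$ is positive
definite on the orthogonal complement of $[\omega_t]H^{2k-2}(M_t)$, which is the kernel of
$[\omega_t]^{n-2k}$. This is (HR).
\end{proof}

\subsection{Consequences}
By \eqref{E:kalkman}, the Duistermaat--Heckman function \cite{DH} is
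\begin{equation}\label{E:DH}
v(t)=\sum_{\mu(p)<t}\frac{(t-\mu(p))^{n-1}}{e(p)} .
\end{equation}
For $n\ge2$ this formula extends $v$ continuously across the critical values.

\begin{corol}\label{cor:DH}
If $\mu$ is index-increasing and $n\ge2$, then $v^{1/(n-1)}$ is concave on $\mu(M)$.
\end{corol}

\begin{proof}
If $n=2$, then $v$ is piecewise linear, and each fixed point $p$ other than the two extrema changes its
slope by $1/e(p)<0$. Let $n\ge3$. Then $v$ is continuously differentiable. It is positive at the regular
values in $\mu(M)$, and also at the interior critical values, by Proposition \ref{prop:standard} with
$k=0$. It therefore suffices to show that the second derivative of $v^{1/(n-1)}$ is nonpositive at each
regular value $t$, that is, that $(n-1)vv''\le(n-2)(v')^2$.

With $Q=Q^1_t$ as in \eqref{E:Qt}, we have
\[
v=Q(t-\mu,t-\mu),\qquad v'=(n-1)\,Q(t-\mu,1),\qquad v''=(n-1)(n-2)\,Q(1,1).
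\]
By \eqref{E:inertia}, $n_+(Q)=g_0=1$. Since $Q(t-\mu,t-\mu)>0$, it follows that
\[
Q(t-\mu,t-\mu)\,Q(1,1)\le Q(t-\mu,1)^2,
\]
which is the required inequality.
\end{proof}

Finally, we record a condition on the Betti numbers under which no hypothesis on the moment map is needed.
For actions with exactly $n+1$ fixed points, the first assertion below is due to Tolman \cite{Tolman}.

\begin{corol}\label{cor:ci}
Suppose that $\dim H^{2k}(M)=1$ for all $0\le 2k<n$. Then $\mu$ is index-increasing. Consequently $M$ and
all of its regular reduced spaces satisfy {\rm(HL)} and {\rm(HR)}.
\end{corol}

\begin{proof}
Let $2k<n$, and let $p_k$ be the unique fixed point with $\lambda=k$. By Proposition \ref{prop:basic}(a),
$W_k$ is spanned by $1,\mu,\dots,\mu^k$, so $f_{p_k}$ is a nonzero polynomial in $\mu$ of degree at most
$k$. By Proposition \ref{prop:basic}(b), $p_k$ is then the only fixed point on its level, and at most $k$
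critical values lie below $\mu(p_k)$. By induction on $k$, the value $\mu(p_k)$ is the $(k+1)$-st smallest
critical value. In the same way, the unique point with $\lambda=n-k$ is alone on the $(k+1)$-st highest
critical level. Any remaining fixed points have $\lambda=n/2$, and they lie on the levels in between. This
proves \eqref{E:incr}.
\end{proof}

\section{Examples}
We illustrate the sign counts in dimension eight, and then the hypothesis \eqref{E:incr} in two familiar
families.

\begin{example}
Let $n=4$ and $k=1$, and assume that $\mu$ is index-increasing. The signs which occur in Proposition
\ref{prop:bound} are:
\[
\begin{array}{c|ccccc}
\lambda(p)&0&1&2&3&4\\ \hline
1/e(p)&+&-&+&-&+\\
(c_1-\mu(p))(c_2-\mu(p))/e(p)&+&-&-&-&+
\end{array}
\]
The diagonal form in the last row has only two positive coefficients, at the minimum and at the maximum.
It is positive semidefinite on the plane spanned by $1$ and $\mu$. Hence $\int_Mx^2[\omega]^2<0$ for every
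nonzero $x\in H^2(M)$ with $x[\omega]^3=0$.

Now let $t=\theta c_1+(1-\theta)c_2$ be a regular value, with $0<\theta<1$. Lemma \ref{lem:rec}(b) and
\eqref{E:upper} give
\[
Q^1_t(f,f)=\theta\sum_{\mu(p)<t}\frac{c_1-\mu(p)}{e(p)}f(p)^2
+(1-\theta)\sum_{\mu(p)>t}\frac{\mu(p)-c_2}{e(p)}f(p)^2 .
\]
Each sum has a single positive coefficient, the first at the minimum and the second at the maximum. These
are the two forms of Lemma \ref{lem:boundary}. Counting signs in the total would only give
$n_+(Q^1_t)\le2$, and Proposition \ref{prop:standard} improves this to $n_+(Q^1_t)=1$.
\end{example}

\begin{example}
Let the circle act effectively on $\CP^n$ with integer weights $a_0<\dots<a_n$. At the $j$-th coordinate
point we have $\lambda=j$, $\mu=a_j$ and $e=\prod_{i\ne j}(a_i-a_j)$. The space $W_k$ consists of the
polynomials in $\mu$ of degree at most $k$, and the function \eqref{E:DH} is a positive multiple of the
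B-spline with knots $a_0,\dots,a_n$. In a general index-increasing action, each interior knot is replaced
by a cluster of knots whose coefficients have a common sign, and the numbers $c_i$ separate the clusters.
\end{example}

\begin{example}
Let the circle act diagonally on $(\CP^1)^n$, and let $\eta$ be the class of area $a_i$ on the $i$-th
factor, where $a_1\ge\dots\ge a_n$. The fixed points correspond to the subsets $I\subset\{1,\dots,n\}$,
with $\lambda(I)=|I|$, and $\eta$ lifts to the function $I\mapsto-\sum_{i\in I}a_i$. Thus $\eta\in\calK$ if
and only if
\[
a_1+\dots+a_j<a_{n-j}+\dots+a_n\qquad(0\le j<n).
\]
By contrast, the lift is constant on the points of each index only when all $a_i$ are equal. For $n=3$,
the class with $(a_1,a_2,a_3)=(1,1,0)$ lies on the boundary of $\calK$ and has $\eta^3=0$. So Theorem
\ref{thm:mixed} does not extend to the closure of $\calK$.
\end{example}

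\end{document}
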